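# $p$-adic uniformization and Galois representations of large dimension, with applications to $GL_2$

Claude

*Autonomous unpublished manuscript*

Let $L/\mathbb Q_p$ be a finite extension and let $G=GL_2(L)$. Schneider and Teitelbaum introduced admissible representations ([ST1], [ST2]) as a common framework for smooth representations, algebraic representations, and those arising from $p$-adic uniformization. For $L=\mathbb Q_p$ the unitary part of this theory is governed by two-dimensional Galois representations ([CDP], [DEG]). Colmez, Dospinescu and Nizioł found this correspondence in the $p$-adic étale cohomology of the Drinfeld coverings $\Sigma_n$ of the $p$-adic upper half plane. Their theorem includes the statement that, for $L=\mathbb Q_p$, no absolutely irreducible Galois representation of dimension at least three embeds in this cohomology ([CDN1] Thm. 0.2).

For $L\ne\mathbb Q_p$, the representations of $G$ obtained from the tower modulo $p$ need not be admissible ([CDN2]). On the Galois side no such change was visible, because the classes coming from Shimura curves have two-dimensional irreducible constituents. One could therefore still hope that the tower attaches two-dimensional parameters to admissible representations. We show that this fails for every $L\neq\mathbb Q_p$.

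**Theorem A:** *If $L\ne\mathbb Q_p$, the $p$-adic étale cohomology of every $\Sigma_n$, $n\geq1$, contains absolutely irreducible Galois representations of arbitrarily large dimension.*

We find them on the curves $\Gamma\backslash\Sigma_n$ for cocompact Schottky groups $\Gamma$. Fix a non-self-dual irreducible representation $\tau$ of the covering group with $\dim\tau>1$. For a general $\Gamma$ of large rank, we prove that the Galois group of $L$ has Zariski dense image in the general linear group of the whole $\tau$-part of $H^1$ (Thm. 4.4). This has the following consequence for Scholze's functor from representations of $G$ to Galois representations.

**Theorem B:** *If $L\ne\mathbb Q_p$ and $N\geq 1$, there is an admissible unitary Banach representation $\Pi$ of $G$ with the following properties. Its endomorphisms are scalars, all its proper closed subrepresentations have smaller Gelfand–Kirillov dimension, and its image under Scholze's functor contains an absolutely irreducible Galois representation of dimension greater than $N$.*

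The mechanism is as follows. The Weil representation attached to the $\tau$-part is a multiple of a single two-dimensional one, whatever $\Gamma$ is. The Hodge filtration is then described by one square matrix for each embedding of $L$, in analogy with the $\mathcal L$-operator of [Tei]. A single matrix always has an eigenvector. With two embeddings, however, the two matrices vary independently when $\Gamma$ moves.

The idea of playing a varying Hodge filtration against a constant Frobenius structure, using all embeddings of the base field, is taken from Lawrence and Venkatesh [LV]. The essential external inputs are Carayol's description of the $\ell$-adic cohomology of the tower and the monodromy theorem of Landesman, Litt and Sawin [LLS].

These results are obstructions, and they fall short of a correspondence for $GL_2(L)$. We do not determine all Galois representations in the tower, and we do not prove that $\Pi$ is topologically irreducible. We also do not decide whether irreducible locally $L$-analytic representations, which involve only one embedding, have two-dimensional parameters.

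## 1. Schottky quotients of the Drinfeld tower

In this section we introduce the curves to be studied and collect their basic properties.

Let $d=[L:\mathbb Q_p]$, let $\varpi$ be a uniformizer of $L$, and let $q$ be the cardinality of the residue field. We write $C$ for a completed algebraic closure of $L$, and $\mathcal G_L$ and $W_L$ for the Galois and Weil groups. The coefficient field $K$ is a finite extension of $\mathbb Q_p$ into which $L$ has $d$ embeddings. We enlarge it when necessary. Let $D$ be the quaternion division algebra over $L$, let $\mathfrak m_D$ be the maximal ideal of its maximal order, and put
$$H_n:=D^\times/\varpi^{\mathbb Z}(1+\mathfrak m_D^n).$$

Let $\Omega$ be the $p$-adic upper half plane over $L$. We denote by $\Sigma_n$ the quotient by $\varpi^{\mathbb Z}$ of the Drinfeld space of level $n$, with its model over $L$. We use three standard facts ([Dri], [RZ], [Str], [Car]; see also [CDN1]).

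**(D1)** The map $\Sigma_n\to\Omega$ is a $G$-equivariant finite étale $H_n$-torsor. The action of $G$ is continuous, and $\varpi\in G$ acts trivially.

**(D2)** The set $\pi_0(\Sigma_{n,C})$ is a torsor under $L^\times/\varpi^{2\mathbb Z}\mathrm{Nrd}(1+\mathfrak m_D^n)$. Up to inversion, $G$ and $D^\times$ act on it through $\det$ and $\mathrm{Nrd}$.

**(D3)** Let $\ell\ne p$, and let $\tau$ be an irreducible representation of $H_n$ of dimension greater than one. Then $\mathrm{Hom}_{H_n}(\tau,H^1_c(\Sigma_{n,C},\overline{\mathbb Q}_\ell))$ is the tensor product of a supercuspidal representation of $G$ and an irreducible smooth two-dimensional representation of $W_L$.

We put $H^1(\Sigma_{n,C},K):=\big(\varprojlim_m H^1_{\text{ét}}(\Sigma_{n,C},\mathbb Z/p^m)\big)\otimes_{\mathbb Z_p} K$. Until section 5 we fix $n$, write $H=H_n$, and fix an absolutely irreducible $K$-representation $\tau$ of $H$ of dimension $r>1$. For a $K[H]$-module $A$ we write $A_\tau:=\mathrm{Hom}_H(\tau,A)$.

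Choose a finite connected $(q+1)$-regular graph without loops which is not bipartite. Such graphs exist with any sufficiently large even number $v$ of vertices, and the first Betti number is then $g=1+v(q-1)/2$. Lift a spanning tree to a subtree $T_0$ of the Bruhat–Tits tree. Orient the remaining $g$ edges. The $i$-th of them has a lift $e_i$ leaving $T_0$ and a lift $e_i'$ entering $T_0$.

**Definition:** *Let $\mathcal P$ be the set of all $\gamma=(\gamma_1,\dots,\gamma_g)\in G^g$ such that $\gamma_ie_i=e_i'$ for all $i$ and the elements $\det\gamma_i$ topologically generate $L^\times/\varpi^{2\mathbb Z}$.*

The set $\mathcal P$ is open in $G^g$. The condition $\gamma_ie_i=e_i'$ restricts $\det\gamma_i$ only through the parity of its valuation, and this parity is odd for at least one $i$. The units of $L$ have $d+1$ topological generators, so $\mathcal P$ is nonempty if $g\ge d+2$. We assume this from now on.

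For $\gamma\in\mathcal P$ the $\gamma_i$ freely generate a group $\Gamma$ which acts freely on the tree, with the chosen graph as quotient. Its image in $PGL_2(L)$ is a cocompact Schottky group ([GvP]). We put
$$Y(\gamma):=\Gamma\backslash\Omega,\qquad X(\gamma):=\Gamma\backslash\Sigma_n,\qquad V(\gamma):=H^1_{\text{ét}}(X(\gamma)_C,K)_\tau,\qquad k:=r(g-1).$$

**Lemma 1.1:**

*i. $X(\gamma)$ is a geometrically connected $H$-torsor over the smooth projective curve $Y(\gamma)$ of genus $g$. The space $V(\gamma)$ has dimension $2k$. For each $\sigma:L\to K$ the space $(H^0(X(\gamma),\Omega^1)\otimes_{L,\sigma}K)_\tau$ has dimension $k$.*

*ii. The pullback map $V(\gamma)\to H^1(\Sigma_{n,C},K)_\tau$ is injective.*

*iii. For $\ell\neq p$ and $\tau$ as in (D3), the $\tau$-part of $H^1(X(\gamma)_C,\overline{\mathbb Q}_\ell)$ is a direct sum of copies of one irreducible smooth two-dimensional representation of $W_L$.*

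Proof: i. Connectedness follows from (D2) and the condition on determinants. The dimensions are given by the Chevalley–Weil formula for an unramified covering.

ii. With coefficients $\mathbb Z/p^m$, the kernel of pullback is $H^1(\Gamma,H^0(\Sigma_{n,C},\mathbb Z/p^m))$. By (D2) the commutator subgroup of $H$ acts trivially on it. The same is then true of the kernel with coefficients $K$. Since $r>1$, this kernel has no $\tau$-part.

iii. We use the spectral sequence of the covering $\Sigma_n\to X(\gamma)$ with compact supports (compare [Har]). We have $H^0_c(\Sigma_{n,C})=0$, and $H^2_c(\Sigma_{n,C})$ has no $\tau$-part. Hence the space in question consists of the $\Gamma$-coinvariants of the space in (D3). ∎

## 2. Moving the Schottky group

In this section we show that the curves $X(\gamma)$ form an analytic family, and that this family is versal at most points.

For $m\geq1$ let $U_m$ be the affinoid group of $2\times2$ matrices congruent to $1$ modulo $\varpi^m$. As a rigid space it is a closed polydisk. For a vertex $t$ of the tree, let $\Omega_t\subseteq\Omega$ be the affinoid above $t$, and let $\Sigma_t\subseteq\Sigma_n$ be its preimage. For large $m$ the group $U_m$ acts on $\Omega_t$.

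**Lemma 2.1:** *For large $m$ the action of $U_m$ on $\Omega_t$ lifts to an $H$-equivariant morphism $U_m\times\Sigma_t\to\Sigma_t$ which induces the given action of each $u\in U_m(L)$.*

Proof: Pull back the torsor $\Sigma_t$ to $U_m\times\Omega_t$ along the action and along the projection. The isomorphisms between these two torsors form a finite étale covering, which has a section over $\{1\}\times\Omega_t$. This section extends to a neighbourhood. Since $\Omega_t$ is quasi-compact, it extends to $U_m\times\Omega_t$ after increasing $m$. This gives a lift.

For $u\in U_m(L)$, this lift and the given action of $u$ differ by one of the finitely many automorphisms of the torsor $\Sigma_t$. Both tend to the identity as $u\to1$, the second one by (D1). They therefore agree after $m$ is increased again. ∎

**Proposition 2.2:** *Every $\gamma^0\in\mathcal P$ has an open neighbourhood of the form $B(L)$, for a closed polydisk $B$ over $L$, with the following properties.*

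*i. There are a smooth projective family of curves $\mathcal Y\to B$ and an $H$-torsor $\mathcal X\to\mathcal Y$ whose fibre at any $\gamma\in B(L)$ is $X(\gamma)\to Y(\gamma)$.*

*ii. The Kodaira–Spencer map of $\mathcal Y\to B$ is surjective at all points of a dense subset of $B(L)$.*

Proof: i. Let $\Omega_0$ be the affinoid above $T_0$, and let $\Omega_i$ be the affinoid above the closed edge $e_i$. Denote by $s_i$ and $t_i$ the origin and the end of $e_i$. The curve $Y(\gamma)$ is obtained by attaching each $\Omega_i$ to $\Omega_0$, along $\Omega_{s_i}$ by the identity and along $\Omega_{t_i}$ by $\gamma_i$.

Take $m$ so large that $U_m$ acts on each $\Omega_i$, trivially on its reduction, and that Lemma 2.1 holds for each $t_i$. Put $B=U_m^g$, and identify $u\in B(L)$ with $(\gamma_i^0u_i)_i$. For large $m$ this tuple lies in $\mathcal P$. Now glue the spaces $\Omega_0\times B$ and $\Omega_i\times B$ as above, using $\gamma_i^0u_i$ in place of $\gamma_i$. This defines $\mathcal Y$. By Lemma 2.1 the same gluing applies to the preimages in $\Sigma_n$, and it defines $\mathcal X$ with the required fibres.

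The gluing of $\mathcal Y$ can be carried out on the standard formal models. The resulting special fibre is a constant family of stable curves. Hence $\mathcal Y$ is projective over $B$ by Grothendieck's existence theorem, and so is its finite covering $\mathcal X$.

ii. The points where the Kodaira–Spencer map is not surjective form an analytic subset of $B$. It suffices to show that this subset is proper. Suppose that it is all of $B$. The map from $B(L)$ to the coarse moduli space of curves then has rank at most $3g-4$ everywhere. Since $\dim B=4g$, the constant rank theorem gives an $L$-analytic submanifold $Z$ of dimension at least $g+4$ inside one fibre.

Schottky groups which uniformize isomorphic curves are conjugate ([Mum], [GvP]). Consequently $Z$ is contained in countably many orbits of the algebraic group $PGL_2\times\mathbb G_m^g$, acting on $GL_2^g$ by conjugation and scaling. These orbits have dimension at most $g+3$. This contradicts Baire's theorem. ∎

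## 3. The period maps

In this section we describe $V(\gamma)$ by $p$-adic Hodge theory. Locally on $\mathcal P$ only the Hodge filtrations vary, and we show that they satisfy no algebraic relation.

We first recall the dictionary to be used (compare [BS] §4). Let $L'/L$ be a finite Galois extension, with $K$ large enough to receive all its embeddings. To a $K$-representation $V$ of $\mathcal G_L$ which is crystalline over $L'$, Fontaine's construction attaches a smooth representation $\omega(V)$ of $W_L$ of the same dimension. The functor $\omega$ is an exact tensor functor.

For each $\sigma:L\to K$, the choice of an extension of $\sigma$ to $L'$ gives an isomorphism of tensor functors $D_{dR}(V)\otimes_{L,\sigma}K\cong\omega(V)$. In this way $\omega$ acquires $d$ exact tensor filtrations $\mathrm{Fil}_\sigma$. By weak admissibility, the sum of the degrees of these $d$ filtrations depends only on the Weil representation $\omega(V)$, and it is additive in $\omega(V)$.

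Fix a family as in Prop. 2.2, and move the centre $0$ of $B$ to an $L$-point at which the Kodaira–Spencer map is surjective. We write $X_b$ and $V_b$ for the objects at $b\in B(L)$, and we put $B_\sigma:=B\otimes_{L,\sigma}K$. After shrinking $B$, the Gauss–Manin connection trivializes $H^1_{dR}(\mathcal X/B)$. By Lemma 1.1.i the Hodge filtration then defines analytic maps
$$\Phi_\sigma:B_\sigma\longrightarrow \mathrm{Gr}\big(k,\ (H^1_{dR}(X_0)\otimes_{L,\sigma}K)_\tau\big).$$

**Proposition 3.1:** *After shrinking $B$ and enlarging $K$, the following hold.*

*i. All $V_b$, for $b\in B(L)$, become crystalline over one finite Galois extension $L'/L$.*

*ii. There are an absolutely irreducible two-dimensional representation $M$ of $W_L$ and a vector space $E$ of dimension $k$ such that $\omega(V_0)\cong M\otimes E$.*

*iii. There are isomorphisms of Weil representations $\omega(V_b)\cong\omega(V_0)$ which carry $\mathrm{Fil}^1_\sigma$ to $\Phi_\sigma(\sigma b)$ for every $\sigma$.*

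Proof: Consider the central idempotent of $\mathbb Q[H]$ belonging to the Galois conjugates of $\tau$. It cuts out a polarized abelian subscheme $A$ of the Jacobian of $\mathcal X/B$, stable under $H$. The $\tau$-parts of the first cohomology of $\mathcal X$ and of $A$ agree. Apply Lemma 1.1.iii to all conjugates of $\tau$. It shows that inertia acts on the $\ell$-adic cohomology of $A_0$ through a finite quotient. Thus $A_0$ has potentially good reduction ([SeT]).

Choose a large integer $N$ prime to $p$, and a finite Galois extension $L'$ over which $A_0$ has good reduction and rational $N$-torsion. After shrinking $B$, the group scheme $A[N]$ is constant over $B_{L'}$. We obtain a map from $B_{L'}$ to a fine moduli scheme of polarized abelian schemes with level structure over $o_{L'}$ ([MFK] Thm. 7.9). The image of $0$ extends to an integral point. Choose an affine neighbourhood of this integral point, and shrink $B$ until the coordinate functions pull back to power series with integral coefficients. Then $A_{L'}$ extends to an abelian scheme $\mathcal A$ over $R':=o_{L'}\langle t_1,\dots,t_{4g}\rangle$, where the $t_i$ are $L$-rational coordinates on $B$.

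Since $R'$ is normal, the action of $H$ and the semilinear action of $\mathrm{Gal}(L'/L)$ extend to $\mathcal A$ ([FC] I.2.7). Shrink $B$ once more, to the polydisk $|t_i|\le|\varpi|$. All fibres $\mathcal A_b$ with $b\in B(L)$ now have the same special fibre $\bar A$, with the same actions of $H$ and $\mathrm{Gal}(L'/L)$.

The crystalline comparison theorem gives i. It also identifies each $D_{cris,L'}(V_b)$ with the $\tau$-part of $H^1_{cris}(\bar A)\otimes K$, compatibly with Frobenius and descent data. The resulting identification of de Rham cohomologies is parallel transport for the Gauss–Manin connection ([BO]; compare [LV] §3). This proves iii.

It remains to prove ii. An element of $H\times W_L$ acts on the $\ell$-adic cohomology of $\bar A$, and on the Weil representation attached to its crystalline cohomology, through the same quasi-endomorphism of $\bar A$ over $\overline{\mathbb F}_p$ ([SeT], [CDT] App. B). The two traces are therefore the same rational number. Both representations are semisimple, because inertia has finite image and the Frobenius endomorphism of an abelian variety is semisimple. Hence they correspond under an isomorphism $\overline{\mathbb Q}_\ell\cong\overline{\mathbb Q}_p$, and ii follows from Lemma 1.1.iii. ∎

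To control the image of $\Phi_\sigma$ we use the following result. Let $\bar r$ be the largest dimension of an irreducible representation of $H$.

**Theorem 3.2:** (Landesman–Litt–Sawin) *Let $S'\to S$ be a connected unramified $H$-covering of a closed oriented surface of genus $g\ge2\bar r+2$. Consider the action on $H^1(S',\mathbb C)$ of the finite index subgroup of the pointed mapping class group of $S$ which preserves the homomorphism $\pi_1(S)\to H$. The identity component of the Zariski closure of its image is the commutator subgroup of the centralizer of $H$ in $Sp(H^1(S',\mathbb C))$.*

Proof: [LLS] Thm. 1.3. ∎

From now until the end of section 4 we assume that $g\geq 2\bar r+2$ and that $\tau$ is not self-dual. The centralizer then acts on $H^1(S',\mathbb C)_\tau$ through its full general linear group. The Zariski closure of the monodromy on this space therefore contains the special linear group.

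**Proposition 3.3:** *Each $\Phi_\sigma$ has Zariski dense image.*

Proof: Let $P$ be a homogeneous polynomial in the Plücker coordinates, with coefficients in $\bar K$, which vanishes on the image. Choose a field embedding $\bar K\to\mathbb C$. Together with $\sigma$, it makes $X_0\to Y_0$ a covering of compact Riemann surfaces.

The Kodaira–Spencer map is surjective at $0$. So the completion of $B$ at $0$ is formally smooth over the universal deformation space of $Y_0$. The étale covering $X_0$ deforms uniquely with $Y_0$, and the Gauss–Manin connection commutes with base change. The Taylor series of $\Phi_\sigma$ is therefore the composite of this formally smooth map with the Taylor series of the complex period map on Teichmüller space.

It follows that $P$ vanishes on a germ of the complex period map, and hence on its whole image. The Zariski closure of this image is stable under monodromy. By Thm. 3.2 it is stable under the special linear group, so it is the whole Grassmannian. ∎

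The next statement expresses the independence of the different embeddings.

**Corollary 3.4:** *Let $Z$ be a proper Zariski closed subset of $\prod_\sigma\mathrm{Gr}(k,M\otimes E)_{\bar K}$. Then*
$$\{b\in B(L):(\Phi_\sigma(\sigma b))_\sigma\in Z\}$$
*is closed and nowhere dense in $B(L)$.*

Proof: Closedness is clear. By Prop. 3.3 the product map $\prod_\sigma\Phi_\sigma$ has Zariski dense image. A suitable equation of $Z$ therefore pulls back to a nonzero analytic function $h$ on the polydisk $\prod_\sigma B_\sigma$.

The map $b\mapsto(\sigma b)_\sigma$ extends to a $K$-linear isomorphism
$$L^{4g}\otimes_{\mathbb Q_p}K\cong\prod_\sigma K^{4g}.$$
Near any point of $B(L)$, the function $b\mapsto h((\sigma b)_\sigma)$ is thus given by a nonzero power series in $\mathbb Q_p$-linear coordinates. It cannot vanish on a nonempty open subset. ∎

## 4. The image of the Galois group

In this section we assume that $L\ne\mathbb Q_p$. We give an open condition on the filtrations which forces the Galois image to be as large as possible. All linear algebra is done over $\bar K$.

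Fix a basis $m_1,m_2$ of $M$. For $A\in\mathrm{End}(E)$ put
$$F(A):=\{m_1\otimes e+m_2\otimes Ae:e\in E\}\subseteq M\otimes E .$$
These graphs form a dense open subset of the Grassmannian. Let $x(\lambda)\subseteq M$ be the line spanned by $m_1+\lambda m_2$. If $A$ has an eigenbasis $v_j$ with eigenvalues $\lambda_j$, then $F(A)=\bigoplus_j x(\lambda_j)\otimes v_j$.

Choose $s\in W_L$ acting nontrivially on $\mathbb P(M)$, and a fixed point $x_0$ of $s$. Since $M$ is irreducible, there is a $t\in W_L$ with $tx_0\ne x_0$. For general $x\in\mathbb P(M)$ the four points $x,sx,tx,tsx$ are distinct. As $x$ approaches $x_0$ they come together in two distinct pairs. Their cross ratio $c(x)$ is therefore a nonconstant rational function.

**Definition:**

*1. An endomorphism $A$ of $E$ is called regular if it has $k$ distinct eigenvalues $\lambda_j$, the four points above are distinct for each $x=x(\lambda_j)$, and the values $c(x(\lambda_j))$ are pairwise distinct.*

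*2. Fix two different embeddings $\sigma_1,\sigma_2$. A tuple of subspaces $(F(A_\sigma))_\sigma$ is called generic if $A_1:=A_{\sigma_1}$ and $A_2:=A_{\sigma_2}$ are regular and the following holds for matrices written in an eigenbasis of $A_1$:*

$(*)$ *For all $i\neq j$, the linear forms $X\mapsto X_{ij}$ and $X\mapsto X_{ji}$ are linearly independent on $\bar K[A_2]$.*

**Lemma 4.1:** *The generic tuples contain a nonempty Zariski open subset of $\prod_\sigma\mathrm{Gr}(k,M\otimes E)$.*

Proof: Regularity is a nonempty open condition, because $c$ is nonconstant. Up to simultaneous conjugation we may take $A_1$ diagonal. For fixed $i\ne j$, condition $(*)$ is open in $A_2$. It holds for the matrix of a cyclic permutation of all $k\geq3$ basis vectors which sends $v_j$ to $v_i$, as one sees by evaluating the two forms on this matrix and on its inverse. So the generic tuples form a dense constructible set. ∎

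In the next two propositions $V$ is a potentially crystalline representation with $\omega(V)=M\otimes E$. We suppose that all its filtrations have jumps $0$ and $1$, and that $(\mathrm{Fil}^1_\sigma)_\sigma=(F(A_\sigma))_\sigma$ is generic.

**Proposition 4.2:** *$V$ is absolutely irreducible.*

Proof: Let $V'$ be a nonzero subrepresentation, defined over a finite extension of $K$. Since $M$ is absolutely irreducible, $\omega(V')=M\otimes U$ for a subspace $U\subseteq E$. The sum of the degrees of the filtrations is additive in the Weil representation, and it equals $dk$ for $V$. Hence
$$\sum_\sigma\dim\big(F(A_\sigma)\cap(M\otimes U)\big)=d\cdot\dim U .$$
The summand for $\sigma$ is the dimension of $\{u\in U:A_\sigma u\in U\}$, which is at most $\dim U$. So $U$ is stable under every $A_\sigma$.

Being stable under $A_1$, the space $U$ contains one of the eigenvectors $v_j$ and is spanned by such eigenvectors. By $(*)$, for each $i\neq j$ there is an $X\in\bar K[A_2]$ with $X_{ij}\ne0$. Thus $U$ contains every $v_i$, and $V'=V$. ∎

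**Proposition 4.3:** *The image of $\mathcal G_L$ is Zariski dense in $GL(V)$.*

Proof: Let $\mathbf G\subseteq GL(M\otimes E)$ be the group of tensor automorphisms of $\omega$ on the Tannakian category generated by $V$. Over $\bar K$ it is isomorphic, together with its representation, to the Zariski closure of the Galois image. It is reductive by Prop. 4.2, and it contains the image of $W_L$. We have to show that its Lie algebra $\mathfrak g$ is all of $\mathfrak{gl}(M\otimes E)$.

1. Each exact tensor filtration of $\omega$ is split by a cocharacter of $\mathbf G$ ([Saa] IV.2). This applies to $\mathrm{Fil}_\sigma$, and hence to its translates under $W_L$. Let $F$ and $F'$ be two translates of $\mathrm{Fil}^1_\sigma$ which are complementary subspaces. The two associated parabolic subgroups of $\mathbf G^0$ contain a common maximal torus, so the two filtrations are split by commuting cocharacters. The first cocharacter then has weight $1$ on $F$ and weight $0$ on $F'$. Therefore $\mathfrak g$ contains the projector onto $F$ along $F'$.

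2. We claim that $\mathfrak g\supseteq\mathfrak{sl}(M)\otimes\bar K[A]$ for $A=A_1$ and for $A=A_2$. Put $F=F(A)$, and let $v_j$ be an eigenbasis of $A$. By regularity the subspaces $F,sF,tF,tsF$ are pairwise complementary. In each plane $M\otimes v_j$ choose a basis $a_j,a_j'$ in which these four subspaces cut out the lines spanned by
$$a_j,\qquad a_j',\qquad a_j+a_j',\qquad c_ja_j+a_j' .$$
The $c_j$ are the cross ratios, in a fixed normalization, so they are pairwise distinct.

Let $N_j$ be the nilpotent map $a_j'\mapsto a_j$ on the $j$-th plane, and let $N_j^-$ be the map $a_j\mapsto a_j'$. Taking differences of the projectors onto $F$ along $sF$, $tF$ and $tsF$, we find $\sum_jN_j$ and $\sum_jc_jN_j$ in $\mathfrak g$. The projectors onto $sF$ along $F$ and $tF$ similarly give $\sum_jN_j^-$. Repeated brackets now give $\sum_jc_j^mN_j\in\mathfrak g$ for all $m\ge0$. Since the $c_j$ are distinct, each $N_j$ lies in $\mathfrak g$. Bracketing with $\sum_jN_j^-$, we see that $\mathfrak g$ contains each $\mathfrak{sl}(M\otimes v_j)$. This proves the claim.

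3. Let $\varepsilon_{ij}$ be the matrix units of an eigenbasis of $A_1$. By step 2, $\mathfrak g$ contains the semisimple algebra $\mathfrak h=\bigoplus_j\mathfrak{sl}(M)\otimes\varepsilon_{jj}$. For $i\ne j$ the space $\mathrm{End}(M)\otimes\varepsilon_{ij}$ is an irreducible $\mathfrak h$-module. Together with $\mathrm{End}(M)\otimes\varepsilon_{ji}$ it forms a full isotypic component of $\mathfrak{gl}(M\otimes E)$.

By $(*)$ there is an $X\in\bar K[A_2]$ with $X_{ij}=1$ and $X_{ji}=0$. For $0\neq y\in\mathfrak{sl}(M)$, step 2 gives $y\otimes X\in\mathfrak g$. Projecting to the isotypic component, we obtain $y\otimes\varepsilon_{ij}\in\mathfrak g$. Hence $\mathfrak g$ contains $\mathrm{End}(M)\otimes\varepsilon_{ij}$ for all $i\neq j$.

These spaces generate $\mathfrak{sl}(M\otimes E)$. The projectors in step 1 have nonzero trace, so $\mathfrak g=\mathfrak{gl}(M\otimes E)$. ∎

We can now prove the main result.

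**Theorem 4.4:** *Suppose that $L\ne\mathbb Q_p$, that $\tau$ is not self-dual and has dimension $r>1$, and that $g\ge\max(d+2,\,2\bar r+2)$. For all $\gamma$ in an open dense subset of $\mathcal P$, the image of $\mathcal G_L$ in $GL(V(\gamma))$ is Zariski dense. In particular, $V(\gamma)$ is absolutely irreducible of dimension $2r(g-1)$.*

Proof: By Prop. 2.2, every nonempty open subset of $\mathcal P$ contains a polydisk $B(L)$ to which section 3 applies. By Prop. 3.1, Cor. 3.4 and Lemma 4.1, the filtrations of $V_b$ form a generic tuple for all $b$ in an open dense subset of $B(L)$. Now apply Prop. 4.3. ∎

## 5. The Drinfeld tower and admissible representations of $GL_2(L)$

In this section we deduce the two theorems of the introduction. We continue to assume that $L\neq\mathbb Q_p$. The first result is a more precise form of Theorem A. Note that $H_n$ is nonabelian for every $n\geq1$.

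**Theorem 5.1:** *Let $\tau$ be any absolutely irreducible representation of $H_n$ of dimension greater than one. For $K$ large enough, $H^1(\Sigma_{n,C},K)_\tau$ contains absolutely irreducible representations of $\mathcal G_L$ of arbitrarily large dimension.*

Proof: If $\tau$ is not self-dual, this follows from Thm. 4.4 and Lemma 1.1.ii by letting $g$ grow.

In general, choose a character $\nu$ of $L^\times/\varpi^{\mathbb Z}$ of finite order such that the central character of $\tau':=\tau\otimes(\nu\circ\mathrm{Nrd})$ has order greater than two. Then $\tau'$ is a non-self-dual representation of $H_{n'}$ for some $n'\ge n$.

By (D2), the $(\nu\circ\mathrm{Nrd})$-eigenspace of $H^0(\Sigma_{n',C},K)$ is a line spanned by a nowhere vanishing function. The group $\mathcal G_L$ acts on this line by a character. Multiplication by the function identifies the $\tau$-part and the $\tau'$-part of $H^1(\Sigma_{n',C},K)$, up to twist by this character. Finally, pullback identifies the $\tau$-parts at the levels $n$ and $n'$. ∎

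We now recall Scholze's functor ([Sch]; see [Pas] for Banach spaces). For admissible smooth $p$-power torsion representations of $G$ it is a cohomological functor $S^i$. Its values are admissible representations of $D^\times$ with a commuting action of $\mathcal G_L$. The group $D^1$ of elements of reduced norm one acts trivially on $S^0$ ([Sch] Prop. 4.7).

For an admissible unitary Banach representation $\Pi$ with unit ball $\Pi^\circ$, put
$$\hat S^i(\Pi):=\big(\varprojlim_m S^i(\Pi^\circ/p^m)\big)[1/p],\qquad \Psi(\Pi):=\mathrm{Hom}_{D^\times}(\tau,\hat S^1(\Pi)).$$
Admissible torsion representations satisfy the descending chain condition, so the $\hat S^i$ again form a cohomological functor. The representation $\hat S^1(\Pi)$ of $D^\times$ is admissible, so $\Psi(\Pi)$ is finite dimensional.

For $\gamma\in\mathcal P$ the group $\Gamma\varpi^{\mathbb Z}$ is discrete and cocompact in $G$. The space $\Pi(\gamma)$ of continuous $K$-valued functions on $G/\Gamma\varpi^{\mathbb Z}$ is therefore an admissible unitary Banach representation.

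**Lemma 5.2:** *The functor $\Psi$ is left exact, and $\Psi(\Pi(\gamma))\cong V(\gamma)$.*

Proof: For $\Pi'\subseteq\Pi$, the group $D^1$ acts trivially on the kernel $Z$ of $\hat S^1(\Pi')\to\hat S^1(\Pi)$. Since $\tau$ has no $D^1$-invariants, we have $\mathrm{Hom}(\tau,Z)=0$. For left exactness it remains to split any extension of $\tau$ by $Z$.

An open normal subgroup $U\subseteq D^1$ acts trivially on $\tau$. It then acts on the extension through a homomorphism $U\to\mathrm{Hom}_K(\tau,Z)$. This homomorphism is zero, because $U$ has finite abelianization. So $D^1$ acts on the extension through a finite quotient. The sum of its nontrivial isotypic components is a $D^\times$-stable complement of $Z$.

For the second assertion we use the isomorphism between the Drinfeld and Lubin–Tate towers. It gives a map from the inverse limit of the curves $\Gamma\backslash\Sigma_{m,C}$ to $\mathbb P^1_C$ with fibres $G/\Gamma\varpi^{\mathbb Z}$. It follows that $\hat S^i(\Pi(\gamma))$ is the completed cohomology $\hat H^i$ of this tower of curves. This is the argument of [Sch] Thm. 6.2, which is stated for Shimura curves but uses only their uniformization.

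By (D2) all these curves are geometrically connected, so $\hat H^0=K$. With $U_n'=1+\mathfrak m_D^n$, the Hochschild–Serre spectral sequence gives an exact sequence
$$0\to H^1(U_n',K)\to H^1(X(\gamma)_C,K)\to(\hat H^1)^{U_n'}\to H^2(U_n',K).$$
The outer terms are Lie algebra cohomology groups, on which $D^\times$ acts trivially. Taking $\tau$-parts proves the assertion. ∎

For an admissible unitary $\Pi\ne0$, let $\delta(\Pi)$ be the pair consisting of the dimension and the multiplicity of the dual of its reduction, as a module over the mod $p$ Iwasawa algebra of a fixed uniform open subgroup. We order these pairs lexicographically. The first entry is the Gelfand–Kirillov dimension $\dim\Pi$.

The pair $\delta(\Pi)$ is independent of the lattice and is unchanged by finite extension of $K$. Subquotients of $\Pi$ have invariant at most $\delta(\Pi)$. By additivity of multiplicities, a closed subrepresentation $\Pi'$ satisfies $\delta(\Pi/\Pi')=\delta(\Pi)$ if and only if $\dim\Pi'<\dim\Pi$.

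The following result, with $g$ large, is Theorem B.

**Theorem 5.3:** *Let $\tau$ and $\gamma$ be as in Thm. 4.4, with $\gamma$ in the open dense subset found there. After a finite extension of $K$, there is a subquotient $\Pi$ of $\Pi(\gamma)$ such that:*

*i. $V(\gamma)$ embeds in $\Psi(\Pi)$;*

*ii. every proper closed subrepresentation of $\Pi$ has dimension less than $\dim\Pi$;*

*iii. $\mathrm{End}_G(\Pi)=K$.*

Proof: Write $V=V(\gamma)$. Consider all subquotients of $\Pi(\gamma)$, over all finite extensions of $K$, which satisfy i. By Lemma 5.2 there is at least one. Choose one with $\delta$ minimal, and call its field of coefficients $K$ again. Closed subrepresentations of an admissible representation satisfy the descending chain condition ([ST2]). We may therefore pass to a closed subrepresentation $\Pi$ which is minimal subject to i. Its invariant $\delta$ is still minimal.

Let $\Pi'$ be a proper closed subrepresentation of $\Pi$. The irreducible representation $V\subseteq\Psi(\Pi)$ meets $\Psi(\Pi')$ trivially. By left exactness it embeds in $\Psi(\Pi/\Pi')$. Hence $\delta(\Pi/\Pi')=\delta(\Pi)$, which proves ii.

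Let $\theta\in\mathrm{End}_G(\Pi)$. It acts on the nonzero finite dimensional space $\mathrm{Hom}_{\mathcal G_L}(V,\Psi(\Pi))$. Choose an irreducible polynomial $P$ over $K$ such that $P(\theta)$ is not injective on this space. By left exactness $\ker P(\theta)$ satisfies i, so $P(\theta)=0$ by minimality.

Over a splitting field of $P$, the representation $\Pi$ is the direct sum of $\deg P$ Galois conjugate eigenspaces of $\theta$. They have the same dimension and the same multiplicity, and one of them satisfies i. The minimality of $\delta$ forces $\deg P=1$. This proves iii. ∎

**Remarks:**

1. For $L=\mathbb Q_p$ there is only one matrix $A_\sigma$, and each of its eigenvectors gives a two-dimensional subrepresentation. This agrees with [CDN1], and it shows where the hypothesis $L\ne\mathbb Q_p$ enters.

2. Congruence subgroups coming from Shimura curves lie outside the open set of Thm. 4.4. For them the Hecke operators away from $p$ commute with the Galois action and decompose $V(\gamma)$.

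3. By Thm. 5.3, when $L\ne\mathbb Q_p$ there is no rule assigning a two-dimensional pseudorepresentation to each admissible unitary $\Pi$ with scalar endomorphisms in such a way that the Galois action on $\hat S^1(\Pi)$ satisfies its Cayley–Hamilton identity. This does not conflict with the categorical conjectures of [EGH], which attach a complex of sheaves to a representation, rather than a single parameter.
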